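\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Real}{Re}

\title{Canonical Heights and the Bad Reduction of Curves\\ with a Repeated CM Factor}
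\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and main results}

We prove that a hyperelliptic curve whose Jacobian has a repeated factor with complex multiplication must degenerate at a supersingular prime.

\begin{theorem}\label{main}
Let $C$ be a hyperelliptic curve of genus at least $2$ over $\Qbar$. Suppose that its Jacobian has an isogeny factor $A^2$, where $A$ is a simple CM abelian variety. Then there is a finite place of $\Qbar$ at which $A$ has supersingular reduction and the stable reduction of $C$ has at least two components of positive geometric genus. In particular, $C$ does not have good reduction everywhere.
\end{theorem}

Special points stay away from the boundary of a Shimura variety. Pila, Shankar and Tsimerman show this for every Shimura variety, outside finitely many primes, as one step in their proof of the Andr\'e--Oort conjecture \cite[Theorem 8.1]{PST}. For a divisor in the interior one expects the opposite: a special point should usually meet it modulo some prime.

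On the modular curve, Habegger \cite{Hab} proved that only finitely many singular moduli are units, and Bilu, Habegger and K\"uhne \cite{BHK} proved that none is. Li \cite{Li} extended this to differences of singular moduli. For curves of genus two the relevant divisor is the locus of products of elliptic curves. Habegger and Pazuki \cite{HP} proved a finiteness theorem for CM curves with everywhere good reduction when the real quadratic subfield is fixed. The bad primes were bounded by Goren and Lauter \cite{GL} for simple Jacobians, and were studied for squares of elliptic curves in \cite{LRV}. Theorem \ref{main} holds in every genus, for every CM field and every order, and it has no exceptions.

Neither hypothesis can be dropped. The curve $y^2=x^5+1$ has a simple CM Jacobian and potentially good reduction everywhere \cite{BMM}. The Klein quartic also has potentially good reduction everywhere, and its Jacobian is isogenous to the cube of a CM elliptic curve \cite{Elk}. The second example is explained by the Gross--Schoen cycle $\Delta_\xi\in \CH^2(C^3)_\Q$ \cite{GS}, where $\xi$ is a divisor of degree one such that $(2g-2)\xi$ is canonical. This cycle vanishes for hyperelliptic curves.

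\begin{theorem}\label{general}
The conclusion of Theorem \ref{main} holds for every curve $C/\Qbar$ of genus $g\geq2$ which has $A^2$ as an isogeny factor of its Jacobian and satisfies $\Delta_\xi=0$. Thus, if such a factor is present and $C$ has good reduction at all the supersingular places of $A$, then the Gross--Schoen cycle of $C$ has infinite order.
\end{theorem}

The same argument evaluates a canonical height in closed form. Let $J$ be the Jacobian of $C$, and let $j:C\to J$ be the map $x\mapsto x-\xi$.

\begin{theorem}\label{height}
Let $C/\Qbar$ be a curve of genus at least $2$ which is hyperelliptic or, more generally, satisfies $\Delta_\xi=0$. Let $A$ be a CM elliptic curve, $a:J\to A^m$ a homomorphism, and $\ol L$ a symmetric line bundle on $A^m$ with its canonical adelic metric. Then the arithmetic self-intersection of $(a\circ j)^*\ol L$ is a rational linear combination of numbers $\log p$. Each prime $p$ that occurs lies below a place where $A$ is supersingular and $C$ has bad stable reduction.
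\end{theorem}

So the N\'eron--Tate height of such a curve in $A^m$ is the logarithm of an algebraic number. The coefficients are given explicitly by the reduction graphs of $C$; see Proposition \ref{finite}.

These results are narrower in scope than the Andr\'e--Oort theorem. A proof of the Zilber--Pink conjecture for mixed Shimura varieties has now been announced (\cite{OAI}; see also \cite{DO}). The natural remaining goals are the analogous conjectures for general variations of Hodge structure, and we do not reach them here.

\subsection{Method of proof}

Let $E$ be the CM field of $A$, and choose two maps $f_1,f_2:C\to A$ which are orthogonal for the polarization of $J$. For $\alpha\in E$, pulling back the Poincar\'e bundle by $f_k\times\alpha f_k$ gives a metrized line bundle on $C\times C$. We intersect one such bundle for $f_1$, one for $f_2$, and the diagonal.

Each of these intersection numbers is a global term, coming from the restriction to the diagonal, plus a sum of local terms. The global term does not change when $\alpha$ is replaced by $\ol\alpha$, but the local terms do. We form two combinations $N^+$ and $N^-$ which differ in exactly this way, and obtain
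\[
N^\pm=h-\sum_v\cE_v^\pm,\qquad \cE_v^\pm\geq0,
\]
with the same $h$ for both signs.

At a complex place $\cE_v^+$ is strictly positive, whereas $\cE_v^-$ vanishes because a CM type contains no pair of conjugate embeddings. At a finite place, $\cE_v^-$ can be non-zero only if the reduction of $A$ has a non-zero endomorphism which is antilinear over $E$, and this forces it to be supersingular. If $C$ is hyperelliptic then $N^+=N^-=0$ by symmetry, so some supersingular place has to contribute.

Triple intersections of correspondences, their relation to the Gross--Schoen cycle, and their decomposition into a global term and local Green integrals are all due to Zhang \cite{Zh10}. The new step is the comparison of the two conjugate expressions, which removes the global term and separates the places by sign. The idea of forcing a prime divisor by archimedean positivity appears in Li's work \cite{Li}, where it is applied to higher Green functions on the modular curve.

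\subsection{Organization of the paper}

In \S\ref{S-intersection} we collect the results on adelic intersection numbers that we use. In \S\ref{S-local} we define and compute the local terms, and in \S\ref{S-global} we prove the global identity. The three theorems are deduced in \S\ref{S-applications}, which also contains a short proof that no singular modulus is a unit.

\section{Intersection Theory on the Square of a Curve}\label{S-intersection}

\subsection{Notation}

Let $K$ be a number field and $C/K$ a smooth projective geometrically connected curve of genus $g\geq 2$. We enlarge $K$ whenever convenient. In particular, we assume that $C$ has split semistable reduction everywhere and that $\xi$ is defined over $K$. Different choices of $\xi$ differ by torsion, which affects none of our statements. If $C$ is hyperelliptic we take $\xi$ to be a Weierstrass point.

\begin{itemize}
\item A \emph{place} $v$ is either an embedding $K\to\C$, or a prime of $K$ with residue field of size $Nv$. In the second case a uniformizer has absolute value $1/Nv$.
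\item $p_1,p_2:C\times C\to C$ are the projections, and $\Delta$ is the diagonal.
\item Line bundles are written additively and have rational coefficients. A bar denotes an integrable adelic metric in the sense of \cite{Zh95}. Intersection numbers are not divided by $[K:\Q]$.
\item For a polarized abelian variety $(B,\lambda_B)$, we let $\ol\Lambda_B$ be the pullback to $B\times B$ of the Poincar\'e bundle under $1\times\lambda_B$, with its canonical metric. At a prime of good reduction this metric comes from the Poincar\'e bundle of the abelian scheme. Jacobians carry their principal polarization.
\item For a homomorphism $a:B\to B'$ of polarized abelian varieties, we put $a^\dagger=\lambda_B^{-1}\circ a^\vee\circ\lambda_{B'}$. The symbol $\Tr$ denotes the trace of an endomorphism on the $\ell$-adic Tate module.
\end{itemize}

The bundle $\ol\Lambda_B$ is symmetric and additive in each variable. For $a,b:B\to B'$ we have
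\begin{equation}\label{adjoint}
(a\times b)^*\ol\Lambda_{B'}=(1\times a^\dagger b)^*\ol\Lambda_B .
\end{equation}
For $t\in\End(J)_\Q$ we define a metrized line bundle on $C\times C$, depending linearly on $t$, by
\[
\ol P(t)=\big(j\times(t\circ j)\big)^*\ol\Lambda_J .
\]

\subsection{Local measures}

Two integrable line bundles $\ol L_1,\ol L_2$ on $C\times C$ determine, for each place $v$, a signed measure $c_1(\ol L_1)c_1(\ol L_2)$ on the analytic space $(C\times C)^\an_v$ \cite{CL}. If $s$ is a non-zero rational section of a third one $\ol L_0$, then by \cite{CT}
\begin{equation}\label{induction}
\ol L_0\cdot\ol L_1\cdot\ol L_2=(\ol L_1\cdot\ol L_2)|_{\operatorname{div}s}-\sum_v\int\log\|s\|_v\;c_1(\ol L_1)c_1(\ol L_2).
\end{equation}
At a complex place the measure is the product of the curvature forms.

Let $v$ be finite. Let $\cC$ be the minimal regular model of $C$ at $v$, and let $C_1,\dots,C_r$ be the components of its special fibre. Then $\cC\times\cC$ is a normal model of $C\times C$ whose special fibre is reduced, with components $C_m\times C_n$. Exactly one point $\eta_{mn}$ of the analytic space reduces to the generic point of $C_m\times C_n$. If both metrics at $v$ come from line bundles $L_1,L_2$ on $\cC\times\cC$, then by definition
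\begin{equation}\label{model}
c_1(\ol L_1)c_1(\ol L_2)=\sum_{m,n}\big(L_1\cdot L_2\cdot[C_m\times C_n]\big)\,\delta_{\eta_{mn}}.
\end{equation}

Let $R_v(m,n)\in\Q$ be the effective resistance between two vertices of the dual graph of the special fibre, every edge having resistance $1$. For real numbers $c_m$ with sum zero, the quantity
\begin{equation}\label{dirichlet}
-\frac12\sum_{m,n}R_v(m,n)\,c_mc_n
\end{equation}
is the energy of the electric current with sources $c_m$. It is therefore positive unless all the $c_m$ vanish.

\subsection{The admissible metric on the diagonal}

We need the following properties of the admissible metric. See \cite{Zh93}, \cite[\S\S2--3]{Zh10}, or \cite[\S2 and Appendix A]{Yuan}.

\begin{theorem}[Arakelov, Zhang]\label{admissible}
There is an integrable metrized line bundle $\ol\Delta$ with underlying bundle $\cO(\Delta)$. Its Green functions $G_v=-\log\|1\|_v$ are continuous away from the diagonal, and the following hold.
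\begin{enumerate}
\item We have $-\ol P(1)=\ol\Delta-p_1^*\ol M_1-p_2^*\ol M_2$ for some integrable line bundles $\ol M_1,\ol M_2$ on $C$.
\item If $v$ is complex and $\nu\neq0$ is a smooth complex $2$-form on $C_v(\C)$ with integral zero, then
\[
\iint G_v(x,y)\,\nu(x)\,\ol\nu(y)>0 .
\]
\item If $v$ is finite, there are real numbers $b_1,\dots,b_r$ such that
\[
G_v(x,y)=\Big(-\tfrac12R_v(m,n)+b_m+b_n\Big)\log Nv
\]
whenever $x,y\in C(\ol K_v)$ reduce to distinct smooth points of the special fibre, lying on $C_m$ and $C_n$ respectively.
\end{enumerate}
\end{theorem}

The formula in (3) also gives the value of $G_v$ at $\eta_{mn}$. Indeed, $\eta_{mn}$ lies off the diagonal, and it is the limit of any sequence of such pairs $(x,y)$ whose reductions eventually leave every proper closed subset of $C_m\times C_n$.

\subsection{Vanishing of triple intersections}

\begin{proposition}\label{vanishing}
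Suppose that $C$ is hyperelliptic, or that $\Delta_\xi=0$. Then $\ol P(t_1)\cdot\ol P(t_2)\cdot\ol P(t_3)=0$ for all $t_1,t_2,t_3\in\End(J)_\Q$.
\end{proposition}

\begin{proof}
Suppose that $C$ is hyperelliptic, with involution $\iota$. Since $\xi$ is a Weierstrass point we have $j\circ\iota=-j$, and hence $(\iota\times1)^*\ol P(t)=-\ol P(t)$. Automorphisms preserve intersection numbers, so the triple product equals its own negative.

In general, Zhang \cite[\S2.2]{Zh10} proves that the triple product equals, up to sign, the Beilinson--Bloch height pairing of $\Delta_\xi$ with its image under the correspondence $t_1\otimes t_2\otimes t_3$. This pairing depends only on rational equivalence classes, so it vanishes when $\Delta_\xi=0$.
\end{proof}

\section{Local Energies}\label{S-local}

\subsection{Setup}\label{setup}

Let $A$ be a simple CM abelian variety such that $A^2$ is an isogeny factor of $J$. Enlarging $K$, we assume that $A$ has good reduction everywhere, and that all homomorphisms $A\to A$ and $J\to A$ are defined over $K$. Then $E=\End(A)_\Q$ is a CM field of degree $2\dim A$. We fix a polarization of $A$. Its Rosati involution is complex conjugation on $E$.

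The $E$-vector space $\Hom(J,A)_\Q$ has dimension at least $2$, and $(a,b)\mapsto ab^\dagger$ is a positive definite hermitian form on it. We may therefore fix non-zero homomorphisms $a_1,a_2:J\to A$ with
\begin{equation}\label{orth}
a_1a_2^\dagger=0 .
\end{equation}
Both are surjective, since $A$ is simple. Put $f_k=a_k\circ j$. For $\alpha\in E$ and $k=1,2$, define
\[
\ol Q_k(\alpha)=(f_k\times\alpha f_k)^*\ol\Lambda_A=\ol P(a_k^\dagger\alpha a_k),
\]
where the second equality is \eqref{adjoint}.

Let $(\alpha_s)$ and $(\beta_s)$ be bases of $E$ over $\Q$ which are dual for the trace form. For embeddings $\sigma,\rho:E\to\C$ we then have
\begin{equation}\label{dual}
\sum_s\sigma(\alpha_s)\rho(\beta_s)=\begin{cases}1&\text{if }\sigma=\rho,\\0&\text{otherwise.}\end{cases}
\end{equation}
We write $\alpha_s^+=\ol\alpha_s$ and $\alpha_s^-=\alpha_s$.

\begin{definition}
For each place $v$ we define two measures and two \emph{local energies} by
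\[
\mu_v^\pm=\sum_s c_1\big(\ol Q_1(\alpha_s^\pm)\big)\,c_1\big(\ol Q_2(\beta_s)\big),\qquad \cE_v^\pm=-\int G_v\,d\mu_v^\pm .
\]
\end{definition}

We shall use the following standard description of $ab^\dagger$. Suppose that two maps $f,f'$ from a smooth projective curve to a polarized abelian variety $B$ induce the homomorphisms $a,b$ on its Jacobian. The polarization identifies bilinear forms on $H^1(B)$ with endomorphisms of $H_1(B)$. Under this identification the form
\begin{equation}\label{cup}
(u,u')\mapsto\int f^*u\cup f'^*u'
\end{equation}
corresponds to $ab^\dagger$, up to a sign independent of all the data. This holds in both Betti and $\ell$-adic cohomology, because the polarization of a Jacobian is given by the cup product.

\subsection{Complex places}

\begin{proposition}\label{complex}
Let $v$ be a complex place. Then $\mu_v^-=0$, and $\mu_v^+$ has zero push-forward under $p_1$ and under $p_2$. Moreover $\cE_v^+>0$ and $\cE_v^-=0$.
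\end{proposition}

\begin{proof}
Let $\Phi$ be the CM type of $A_v$. Choose holomorphic $1$-forms $\omega_\sigma$ on $A_v$, for $\sigma\in\Phi$, with $\alpha^*\omega_\sigma=\sigma(\alpha)\omega_\sigma$. They are orthogonal for the polarization, because the Rosati involution is complex conjugation. We may thus scale them so that the polarization has invariant form $\frac i2\sum_\sigma\omega_\sigma\wedge\ol\omega_\sigma$. The curvature of $\ol\Lambda_A$ is then
\[
\frac i2\sum_{\sigma\in\Phi}\big(\omega_\sigma(x)\wedge\ol\omega_\sigma(y)+\omega_\sigma(y)\wedge\ol\omega_\sigma(x)\big).
\]
Put $u_\sigma=f_1^*\omega_\sigma$ and $w_\sigma=f_2^*\omega_\sigma$. Pulling back, we find
\begin{align*}
c_1\big(\ol Q_1(\alpha)\big)&=\frac i2\sum_{\sigma\in\Phi}\Big(\ol{\sigma(\alpha)}\,u_\sigma(x)\wedge\ol u_\sigma(y)+\sigma(\alpha)\,u_\sigma(y)\wedge\ol u_\sigma(x)\Big),\\
c_1\big(\ol Q_2(\beta)\big)&=\frac i2\sum_{\rho\in\Phi}\Big(\ol{\rho(\beta)}\,w_\rho(x)\wedge\ol w_\rho(y)+\rho(\beta)\,w_\rho(y)\wedge\ol w_\rho(x)\Big).
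\end{align*}
Two holomorphic $1$-forms on a curve have zero wedge product, so only the cross terms survive when we multiply. With $\nu_{\sigma\rho}=\frac i2u_\sigma\wedge\ol w_\rho$, the result is
\[
c_1\big(\ol Q_1(\alpha)\big)\,c_1\big(\ol Q_2(\beta)\big)=-2\Real\sum_{\sigma,\rho\in\Phi}\ol{\sigma(\alpha)}\,\rho(\beta)\;\nu_{\sigma\rho}(x)\,\ol\nu_{\sigma\rho}(y).
\]

We now sum over $s$ and apply \eqref{dual}. In $\mu_v^-$ the coefficient of the pair $(\sigma,\rho)$ vanishes unless $\ol\sigma=\rho$, which is impossible for two elements of $\Phi$. Hence $\mu_v^-=0$. In $\mu_v^+$ only the pairs with $\sigma=\rho$ remain, so
\[
\mu_v^+=-2\Real\sum_{\sigma\in\Phi}\nu_{\sigma\sigma}(x)\,\ol\nu_{\sigma\sigma}(y).
\]
Each $\nu_{\sigma\sigma}$ has integral zero by \eqref{orth} and \eqref{cup}, and so both push-forwards vanish. Each $\nu_{\sigma\sigma}$ is non-zero, because $a_1$ and $a_2$ are surjective. Thus $\cE_v^+>0$ by Theorem \ref{admissible}(2).
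\end{proof}

\subsection{Endomorphisms of the reduction}

Now let $v$ be finite. Let $\cA$ be the abelian scheme extending $A$ at $v$, let $A_0$ be its geometric special fibre, and put $D=\End(A_0)_\Q$. This algebra contains $E$, and $\langle x,y\rangle=\Tr(xy^\dagger)$ is a positive definite symmetric bilinear form on it with values in $\Q$. Define
\[
D^+=\{x\in D: x\gamma=\gamma x\text{ for all }\gamma\in E\},\qquad
D^-=\{x\in D: x\gamma=\ol\gamma x\text{ for all }\gamma\in E\},
\]
and write $x^\pm$ for the orthogonal projection of $x$ to $D^\pm$.

\begin{lemma}\label{projectors}
For $x\in D$ we have $x^+=\sum_s\alpha_sx\beta_s$ and $x^-=\sum_s\ol\alpha_sx\beta_s$.
\end{lemma}

\begin{proof}
Write $D\otimes\C=\bigoplus D_{\sigma,\rho}$, where $E$ acts on $D_{\sigma,\rho}$ by $\sigma$ from the left and by $\rho$ from the right. By \eqref{dual}, the two sums define the projections to $\bigoplus_\sigma D_{\sigma,\sigma}=D^+\otimes\C$ and to $\bigoplus_\sigma D_{\sigma,\ol\sigma}=D^-\otimes\C$. In particular they do not depend on the choice of dual bases.

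The adjoint of $x\mapsto\alpha x\beta$ is $x\mapsto\ol\alpha x\ol\beta$, and $(\ol\alpha_s)$, $(\ol\beta_s)$ are again dual bases. Both projections are therefore self-adjoint.
\end{proof}

\begin{lemma}\label{supersingular}
If $D^-\neq0$ then $A_0$ is supersingular.
\end{lemma}

\begin{proof}
Let $x\in D^-$ be non-zero. Choose a finite extension $\F_q$ of the residue field over which $x$ is defined, and let $\pi$ be the corresponding Frobenius endomorphism. It commutes with $x$ and with $E$. Since $[E:\Q]=2\dim A_0$, the field $E$ is its own centralizer in $D$, and so $\pi\in E$. Hence $\pi x=x\pi=\ol\pi x$. As $E$ is a field and $x\neq0$, this gives $\pi=\ol\pi$. Thus $\pi^2=\pi\ol\pi=q$.
\end{proof}

\subsection{Finite places}

The maps $f_1,f_2$ extend to morphisms $\cC\to\cA$. Indeed, their indeterminacy is resolved by blowing up closed points of the regular surface $\cC$, and the exceptional curves are contracted because an abelian variety contains no rational curve.

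Let $\tilde C_m$ be the normalization of $C_m$ over the algebraic closure of the residue field, and let $J_m$ be its Jacobian. The extension of $f_k$ induces a homomorphism $a_{k,m}:J_m\to A_0$. We set
\[
x_m=a_{1,m}a_{2,m}^\dagger\in D .
\]
Note that $x_m=0$ if $\tilde C_m$ has genus zero.

\begin{lemma}\label{sumzero}
We have $\sum_mx_m=0$.
\end{lemma}

\begin{proof}
Work over the strict henselization at $v$, and let $\ell$ be a prime invertible there. The groups $H^1(\cA,\Q_\ell)$, $H^1(A_0,\Q_\ell)$ and $H^1(A_{\ol K},\Q_\ell)$ are identified by restriction. For two classes $u,u'$ in this group, consider $f_1^*u\cup f_2^*u'\in H^2(\cC,\Q_\ell)$. The special fibre is reduced, so the degree of this class on the generic fibre is the sum of its degrees on the curves $\tilde C_m$. By \eqref{cup}, this says that $\sum_mx_m$ is the reduction of $a_1a_2^\dagger$, which is zero.
\end{proof}

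\begin{proposition}\label{finite}
Let $v$ be a finite place. The measures $\mu_v^\pm$ have zero push-forward under $p_1$ and under $p_2$, and
\[
\cE_v^\pm=-\frac12\sum_{m,n}R_v(m,n)\,\langle x_m^\pm,x_n^\pm\rangle\,\log Nv .
\]
Both energies are non-negative rational multiples of $\log Nv$, and both vanish if $C$ has good reduction at $v$. If $\cE_v^-\neq0$, then $A_0$ is supersingular and at least two of the curves $\tilde C_m$ have positive genus.
\end{proposition}

\begin{proof}
The metric on $\ol Q_k(\alpha)$ at $v$ comes from a line bundle on $\cC\times\cC$, namely the pullback of the Poincar\'e bundle of $\cA$. Its restriction to $\tilde C_m\times\tilde C_n$ has degree zero on the fibres of both projections. By \eqref{adjoint}, it is a correspondence inducing the homomorphism $a_{k,m}^\dagger\alpha a_{k,n}:J_n\to J_m$.

By Weil's formula, two such correspondences which induce $\phi$ and $\psi$ have intersection number $-\Tr(\phi^\dagger\psi)$. Therefore
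\[
Q_1(\alpha)\cdot Q_2(\beta)\cdot[C_m\times C_n]
=-\Tr\big(a_{1,n}^\dagger\,\ol\alpha\,a_{1,m}\,a_{2,m}^\dagger\,\beta\,a_{2,n}\big)
=-\Tr\big(\ol\alpha\,x_m\,\beta\,x_n^\dagger\big).
\]
Summing over $s$, and using \eqref{model} and Lemma \ref{projectors}, we obtain
\[
\mu_v^\pm=-\sum_{m,n}\langle x_m^\pm,x_n\rangle\,\delta_{\eta_{mn}}=-\sum_{m,n}\langle x_m^\pm,x_n^\pm\rangle\,\delta_{\eta_{mn}} .
\]

Lemma \ref{sumzero} gives $\sum_mx_m^\pm=0$. The point $p_1(\eta_{mn})$ depends only on $m$ and the point $p_2(\eta_{mn})$ depends only on $n$, so both push-forwards vanish. For the same reason, the terms $b_m+b_n$ of Theorem \ref{admissible}(3) contribute nothing to the integral of $G_v$. This proves the formula for $\cE_v^\pm$.

Expanding the $x_m^\pm$ in an orthonormal basis of $D\otimes\mathbb{R}$ writes $\cE_v^\pm/\log Nv$ as a sum of expressions \eqref{dirichlet}. It is therefore non-negative, and it is zero when the special fibre has only one component.

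Finally, suppose that $\cE_v^-\neq0$. Then some $x_m^-$ is non-zero, so $A_0$ is supersingular by Lemma \ref{supersingular}. The $x_m^-$ have sum zero, so at least two of them are non-zero. The corresponding curves $\tilde C_m$ have positive genus.
\end{proof}

\section{The Global Identity}\label{S-global}

We keep the notation of \S\ref{setup}, and define
\[
N^\pm=-\sum_s\ol P(1)\cdot\ol Q_1(\alpha_s^\pm)\cdot\ol Q_2(\beta_s),\qquad
h=\sum_s\big(\ol Q_1(\alpha_s)\cdot\ol Q_2(\beta_s)\big)\big|_\Delta .
\]

\begin{theorem}\label{identity}
For both signs we have $N^\pm=h-\sum_v\cE_v^\pm$.
\end{theorem}

\begin{proof}\textrm{ }

\medskip\noindent\emph{Step 1: Bundles pulled back from a factor.}\medskip

Let $\ol M$ be an integrable line bundle on $C$. We claim that, for $k=1,2$,
\begin{equation}\label{pullbacks}
\sum_sp_k^*\ol M\cdot\ol Q_1(\alpha_s^\pm)\cdot\ol Q_2(\beta_s)=0 .
\end{equation}
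We treat $k=1$, the other case being symmetric. Apply \eqref{induction} to the pullback of a rational section of $M$. The integrals vanish, because $\mu_v^\pm$ has zero push-forward under $p_1$ by Propositions \ref{complex} and \ref{finite}. It remains to show that $\ol Q_1(\alpha)\cdot\ol Q_2(\beta)$ is zero on $\{x\}\times C$ for every closed point $x$ of $C$.

On this curve both bundles are pullbacks of algebraically trivial line bundles on $A$ with their canonical metrics. They have zero curvature at the complex places, and degree zero on every vertical component. Up to sign, their classes in $J(\Qbar)_\Q$ are $a_1^\dagger y_1$ and $a_2^\dagger y_2$, where $y_1=\ol\alpha f_1(x)$ and $y_2=\ol\beta f_2(x)$. By the theorem of Faltings and Hriljac \cite{Fa,Hr}, their intersection number is a multiple of the N\'eron--Tate pairing of these two classes. That pairing equals the pairing of $y_1$ with $a_1a_2^\dagger y_2$ on $A$, which is zero by \eqref{orth}. This proves \eqref{pullbacks}.

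\medskip\noindent\emph{Step 2: Restriction to the diagonal.}\medskip

By Theorem \ref{admissible}(1) and \eqref{pullbacks}, we may replace $-\ol P(1)$ by $\ol\Delta$ in the definition of $N^\pm$. Applying \eqref{induction} to the section $1$ of $\cO(\Delta)$ gives
\[
N^\pm=\sum_s\big(\ol Q_1(\alpha_s^\pm)\cdot\ol Q_2(\beta_s)\big)\big|_\Delta-\sum_v\cE_v^\pm .
\]

\medskip\noindent\emph{Step 3: The two global terms agree.}\medskip

The restriction of $\ol Q_1(\alpha)$ to $\Delta$ is the pullback under $f_1$ of the bundle $(1,\alpha)^*\ol\Lambda_A$ on $A$. By \eqref{adjoint} and the symmetry of $\ol\Lambda_A$,
\[
(1,\alpha)^*\ol\Lambda_A=(\ol\alpha,1)^*\ol\Lambda_A=(1,\ol\alpha)^*\ol\Lambda_A .
\]
Hence $\ol Q_1(\alpha_s^+)$ and $\ol Q_1(\alpha_s^-)$ have the same restriction to $\Delta$, and the first sum in Step 2 equals $h$ for both signs.
\end{proof}

\begin{corollary}\label{balance}
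If $C$ is hyperelliptic, or if $\Delta_\xi=0$, then
\[
h=\sum_{v\text{ finite}}\cE_v^-=\sum_{\text{all }v}\cE_v^+>0 .
\]
\end{corollary}

\begin{proof}
Each $\ol Q_k(\alpha)$ has the form $\ol P(t)$, so $N^+=N^-=0$ by Proposition \ref{vanishing}. Now combine Theorem \ref{identity} with Propositions \ref{complex} and \ref{finite}.
\end{proof}

\section{Applications}\label{S-applications}

\subsection{Bad reduction}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
By Corollary \ref{balance} there is a finite place $v$ with $\cE_v^-\neq0$. By Proposition \ref{finite}, $A$ is supersingular at $v$ and the minimal regular model of $C$ has two components of positive geometric genus there. The map to the stable model contracts only rational curves, so both components survive.
\end{proof}

For example, Theorem \ref{general} shows without any computation that the Gross--Schoen cycle of the Klein quartic has infinite order. The related Ceresa cycle of this curve was studied through its periods by Tadokoro \cite{Tad}.

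\subsection{Canonical heights}

\begin{proof}[Proof of Theorem \ref{height}]
Let $\ol O$ be the line bundle on $A$ defined by the origin, with its canonical metric, and give $A$ the corresponding polarization. For $b\in\Hom(J,A)$ put $\ol L_b=(b\circ j)^*\ol O$. This is quadratic in $b$, so it extends to $\Hom(J,A)_\Q$. From $[2]^*\ol O=4\ol O$ we get $16\,\ol O^2=4\,\ol O^2$, so that $\ol O^2=0$. By the projection formula,
\begin{equation}\label{isotropic}
\ol L_b^{\,2}=0\qquad\text{for every }b .
\end{equation}

With rational coefficients, the symmetric line bundles on $A^m$ are spanned by pullbacks of $O$ under homomorphisms $A^m\to A$. This is compatible with canonical metrics. It therefore suffices to show that every product $\ol L_b\cdot\ol L_{b'}$ has the stated form.

We first reduce to the case where $b$ and $b'$ are orthogonal. Write $b'=\gamma b+c$ with $\gamma\in E$ and $bc^\dagger=0$. Let $\ol M$ be the pullback of $\ol\Lambda_A$ under $(\gamma b\circ j,\,c\circ j)$. For every integer $n$ we have
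\[
\ol L_{\gamma b+nc}=\gamma\ol\gamma\,\ol L_b+n\ol M+n^2\ol L_c .
\]
By \eqref{isotropic} the square of this bundle vanishes for all $n$. The coefficient of $n$ gives $\gamma\ol\gamma\,\ol L_b\cdot\ol M=0$. Since $\ol M=0$ when $\gamma=0$, we have $\ol L_b\cdot\ol M=0$ in all cases. Hence $\ol L_b\cdot\ol L_{b'}=\ol L_b\cdot\ol L_c$.

If $b$ or $c$ is zero there is nothing more to prove. Otherwise we clear denominators and take $a_1=b$, $a_2=c$ in \S\ref{setup}. Let $\theta\in E$ be non-zero with $\ol\theta=-\theta$, and use the dual bases $(1,\theta)$ and $(\frac12,\frac1{2\theta})$. The restriction of $\ol Q_1(\theta)$ to $\Delta$ is zero, by Step 3 in the proof of Theorem \ref{identity}. The restriction of $\ol Q_k(1)$ is $2\ol L_{a_k}$. Thus $h=2\,\ol L_b\cdot\ol L_c$, and Corollary \ref{balance} gives
\[
\ol L_b\cdot\ol L_c=\frac12\sum_{v\text{ finite}}\cE_v^- .
\]
The theorem now follows from Proposition \ref{finite}.
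\end{proof}

Let $\omega_a^2$ be the admissible self-intersection of the dualizing sheaf of $C$ \cite{Zh93}, and let $\varphi$ be the local invariant of \cite{Zh10}. At a complex place this is the Kawazumi--Zhang invariant.

\begin{corollary}
Let $C/K$ be a hyperelliptic curve whose Jacobian is isogenous to a power of a CM elliptic curve. Then $\omega_a^2$ and $\sum_{v:K\to\C}\varphi(C_v)$ are rational linear combinations of logarithms of primes.
\end{corollary}

\begin{proof}
Let $\ol\Theta$ be a symmetric theta bundle on $J$ with its canonical metric. By \cite[\S3]{Zh95}, $\omega_a^2$ is a rational multiple of $(j^*\ol\Theta)^2$. With rational coefficients $\ol\Theta$ is a pullback under an isogeny $J\to A^g$, so Theorem \ref{height} applies to it.

For a hyperelliptic curve, \cite[\S1.3]{Zh10} gives
\[
\frac{2g+1}{2g-2}\,\omega_a^2=\sum_{v:K\to\C}\varphi(C_v)+\sum_{v\text{ finite}}\varphi(C_v)\log Nv .
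\]
The invariants at the finite places are rational numbers, and the second claim follows.
\end{proof}

In genus two, Pioline \cite{Pio} has expressed $\varphi$ as a theta lift, which offers a different route to its values at CM points.

\subsection{Singular moduli}

The case of genus two recovers the theorem of \cite{BHK}, together with part of \cite{Li}. We write $\mathrm{j}(A)$ for the modular invariant of an elliptic curve.

\begin{corollary}
No singular modulus is an algebraic unit. Nor is the difference of two singular moduli belonging to the same imaginary quadratic field.
\end{corollary}

\begin{proof}
Let $A,A'$ be elliptic curves over an algebraically closed field of characteristic different from $2$, and let $\psi:A[2]\to A'[2]$ be an isomorphism. The quotient of $A\times A'$ by the graph of $\psi$ is principally polarized. It is the Jacobian of a smooth curve of genus two unless $\psi$ is induced by an isomorphism $A\to A'$ \cite[\S3]{HLP}.

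Suppose now that $A,A'$ are isogenous CM elliptic curves over $\Qbar$, and that $\psi$ is not induced by an isomorphism. Apply Theorem \ref{main} to the resulting curve, and let $v$ be the place it provides. If $v$ lies above $2$, then $\mathrm{j}(A)\equiv\mathrm{j}(A')\equiv0$ modulo $v$, since $0$ is the only supersingular invariant in characteristic $2$. If $v$ is odd, the Jacobian reduces to a polarized product of elliptic curves. So $\psi$ is then induced modulo $v$ by an isomorphism between the reductions of $A$ and $A'$.

If $\mathrm{j}(A)\neq\mathrm{j}(A')$, we may use any $\psi$, and in both cases $\mathrm{j}(A)\equiv\mathrm{j}(A')$ modulo $v$. This proves the second statement.

For the first, suppose that $\mathrm{j}(A)\neq0$. Take $A'=A$, and let $\psi$ have order $3$. It is not induced by an automorphism, since $A$ has $2$ or $4$ automorphisms. If $v$ is odd, the reduction of $A$ has an automorphism of order divisible by $3$, so its invariant is $0$. In both cases $\mathrm{j}(A)\equiv0$ modulo $v$.
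\end{proof}

\end{document}
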